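\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\DD}{\mathbf{d}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\BS}{BS}

\title[Orbifold amalgams and stability in permutations]{Orbifold amalgams without $F_2\times\bbZ$ are stable in permutations}
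\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite graph of virtually cyclic and hanging Fuchsian groups with virtually cyclic edge groups is stable in permutations if and only if it does not contain $F_2\times\bbZ$. For arbitrary finitely generated virtually free vertex groups the same condition characterizes flexible stability, while strict stability can fail even for a hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

Stability in permutations, or P-stability, asks that permutations which nearly satisfy the relations of a group be near permutations which satisfy them exactly (see \S\ref{sec:notions}). Lazarovich and Levit \cite{LL} established it for finitely generated virtually free groups, that is, for finite graphs of finite groups. We allow the edge groups to be infinite.

Consider a finite graph of groups whose edge groups are virtually cyclic (finite or two-ended). A vertex is \emph{hanging} if its group is not virtually cyclic and acts properly and cocompactly by isometries on a convex set $\Sigma\subsetneq\mathbb H^2$ bounded by disjoint geodesic lines, in such a way that each infinite incident edge group preserves a boundary line. Reflections and a finite kernel are permitted. If every vertex is virtually cyclic or hanging, we call the fundamental group an \emph{orbifold amalgam}. We determine which of these groups are stable.

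\begin{theoremA}\label{thm:A}
An orbifold amalgam is P-stable if and only if it has no subgroup isomorphic to $F_2\times\bbZ$.
\end{theoremA}

When all vertex groups are finite this is the theorem of \cite{LL}. For a single infinite cyclic vertex with a single loop it is the classification of P-stable Baumslag--Solitar groups \cite{AP,BLT,Ioana}. These results are used in our proof, and the ``only if'' direction rests on the work of Ioana \cite{Ioana}. Earlier combination theorems for P-stability \cite{AP2,GS} concern finite edge groups.

\begin{corollary}\label{cor:examples}
The following groups are P-stable:
\begin{enumerate}
\item all hyperbolic orbifold amalgams, such as the branched surface groups $\gen{a_1,b_1,\dots,a_k,b_k\mid [a_1,b_1]=\dots=[a_k,b_k]}$,
\item the groups $\gen{x_1,\dots,x_k\mid x_1^{n_1}\cdots x_k^{n_k}}$ with $k\ge3$ and all $n_i\neq0$,
\item the groups $\gen{a,b,t\mid t[a,b]t^{-1}=[a,b]^n}$ with $n\ne0$.
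\end{enumerate}
\end{corollary}

The first item includes closed hyperbolic surface groups. Lazarovich, Levit and Minsky \cite{LLM} showed that the orientable ones are \emph{flexibly} P-stable, meaning that a small proportion of new points may be added during the correction.

One would like to allow arbitrary virtually free vertex groups in Theorem \ref{thm:A}. This is possible for flexible stability, and also for \emph{weak} stability, where no points are added but only sofic approximations are corrected.

\begin{theoremA}\label{thm:B}
Let $G$ be the fundamental group of a finite graph of finitely generated virtually free groups with virtually cyclic edge groups. Then $G$ is flexibly P-stable if and only if it has no subgroup isomorphic to $F_2\times\bbZ$. In that case $G$ is also weakly P-stable.
\end{theoremA}

For P-stability itself it is not possible. A single free vertex group which is neither cyclic nor hanging can destroy the conclusion of Theorem \ref{thm:A}.

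\begin{theoremA}\label{thm:C}
One can attach finitely many compact planar surfaces to a finite graph along their boundaries so that the fundamental group is hyperbolic, flexibly P-stable and weakly P-stable, but not P-stable.
\end{theoremA}

\subsection*{A combination theorem}
The positive results follow from a statement about \emph{tame} graphs of groups (Definition \ref{def:tame}). Their vertices are divided into two sets $V_0$ and $V_1$, and every edge with infinite group joins one to the other. The groups at $V_0$ are virtually free with almost malnormal edge groups. The groups at $V_1$ are subject only to a separability condition. It holds if they are residually finite and virtually retract onto their infinite edge groups.

\begin{theorem}\label{thm:comb}
Let $G$ be the fundamental group of a tame graph of groups in which $G_v$ is flexibly P-stable for all $v\in V_1$.
\begin{enumerate}
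\item The group $G$ is flexibly P-stable.
\item If $G_v$ is amenable for all $v\in V_1$, then $G$ is weakly P-stable.
\item If in addition all vertices of $V_0$ are hanging, then $G$ is P-stable.
\end{enumerate}
\end{theorem}

The plan of the proof is described in \S\ref{sec:tame}. We obtain no rate of stability in parts (2) and (3).

\section{Three notions of stability}\label{sec:notions}

Let $G$ be a group with a fixed finite generating set. A \emph{$G$-set} always means a finite one. An \emph{asymptotic action} is a sequence of maps $\rho_n:G\to\Sym(X_n)$, with $X_n$ finite, such that for all $g,g'\in G$ the permutations $\rho_n(gg')$ and $\rho_n(g)\rho_n(g')$ differ at $o(|X_n|)$ points. It is a \emph{sofic approximation} if $\rho_n(g)$ has $o(|X_n|)$ fixed points for each $g\neq1$.

\begin{definition}
The group $G$ is \emph{flexibly P-stable} if for every asymptotic action there are $G$-sets $Y_n\supset X_n$ with $|Y_n|/|X_n|\to1$ on which each $g\in G$ agrees with $\rho_n(g)$ outside $o(|X_n|)$ points. It is \emph{P-stable} if one can always take $Y_n=X_n$, and \emph{weakly P-stable} if such actions on $Y_n=X_n$ exist for all sofic approximations.
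\end{definition}

It suffices to treat sequences with $|X_n|\to\infty$. A \emph{$\delta$-isomorphism} of $G$-sets is a partial bijection which misses at most a $\delta$-fraction of each set and commutes with the generators outside a $\delta$-fraction of the points.

\subsection*{Ultraproducts}
Let $\XX$ be the ultraproduct of the sets $X_n$ along a non-principal ultrafilter, with its Loeb probability measure $\mu$. We ignore null sets. A bijection between measurable subsets of $\XX$ is \emph{internal} if it is the restriction of an ultraproduct of permutations. By the usual diagonal argument, a countable union of internal bijections with disjoint domains and disjoint ranges is internal. Actions on subsets of $\XX$ are always by internal bijections. They correspond to asymptotic actions along the ultrafilter.

The \emph{type} of an action of $G$ on $A\subset\XX$ is the image of $\mu|_A$ under the map $x\mapsto\Stab_G(x)$. We need the following form of a theorem of Newman and Sohler \cite{NS}; see also \cite{Elek} and \cite[\S6]{BLT}.

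\begin{theorem}\label{thm:NS}
Two actions of a finitely generated amenable group on subsets of $\XX$ which have the same type are conjugate by an internal bijection.
\end{theorem}

\section{Tame graphs of groups}\label{sec:tame}

Let $\calG$ be a finite graph of finitely generated groups with virtually cyclic edge groups and fundamental group $G$. Each edge $e$ is oriented from $o(e)$ to $t(e)$, and is called \emph{infinite} if $G_e$ is. Subgroups $E_1,\dots,E_k$ of a group form an \emph{almost malnormal family} if $gE_ig^{-1}\cap E_j$ is finite unless $i=j$ and $g\in E_i$.

Suppose that each infinite edge $e$ is given an infinite cyclic normal subgroup $\gen{z_e}\lhd G_e$ and an integer $\nu_e\geq1$. A $G_e$-set is \emph{admissible} if the order of $z_e$ on it is coprime to $\nu_e$. A $G_v$-set is admissible if its restrictions to all infinite edge groups at $v$ are.

\begin{definition}\label{def:tame}
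The graph of groups $\calG$ is \emph{tame} if, for some choice of these data and some partition $V_0\sqcup V_1$ of the vertices, every infinite edge goes from $V_1$ to $V_0$ and the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item For $v\in V_0$ the group $G_v$ is virtually free, and the infinite edge groups at $v$ form an almost malnormal family in it.
\item For $v\in V_1$ the group $G_v$ is residually finite and every $G_v$-set is admissible. Moreover there is $c$ such that, for each infinite edge $e$ at $v$, every admissible transitive $G_e$-set $\tau$ embeds in a $G_v$-set with at most $c|\tau|$ points.
\end{enumerate}
\end{definition}

If $G_e$ is a retract of a finite index subgroup of $G_v$, then the requirements concerning $e$ hold with $\nu_e=1$: pull $\tau$ back along the retraction and induce.

\subsection*{Notations}
We assume that $\calG$ is tame until \S\ref{sec:main}. As in \cite{LL}, the symbol $\prec$ denotes inequality up to a multiplicative constant. The constant depends only on the fixed groups and on any parameters shown as subscripts.

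\subsection*{Families and their discrepancy}
A \emph{family} $X=(X_v)$ consists of a $G_v$-set for each vertex $v$, and $|X|=\sum_v|X_v|$. It is admissible if every $X_v$ is. Following \cite{LL}, define its \emph{discrepancy} by
\[\DD(X)=\big([X_{t(e)}]-[X_{o(e)}]\big)_e ,\]
where the $e$-coordinate lies in the free abelian group on the isomorphism classes of transitive $G_e$-sets. We use the $\ell^1$-norm in which the class of $\tau$ has weight $|\tau|$. A $G$-set amounts to a family together with $G_e$-isomorphisms $X_{o(e)}\to X_{t(e)}$. Such a family is admissible and has discrepancy zero.

Call $\calG$ \emph{efficient} if for every admissible family $X$ there is a $G$-set in which each $X_v$ embeds. A graph of finite groups is efficient, since we can induce to a finite quotient of $G$ in which all vertex groups embed.

\begin{observation}\label{obs:lattice}
Every subset $\Omega\subset\bbZ^n$ contains finitely many elements $u_j$ such that each $u\in\Omega$ can be written as $\sum a_ju_j$ with $a_j\in\bbZ$ and $\sum|a_j|\prec_\Omega\|u\|$.
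\end{observation}

Indeed, the subgroup generated by $\Omega$ is finitely generated and undistorted.

\begin{lemma}\label{lem:bounded}
Assume that $\calG$ is efficient. If $X$ is an admissible family and $\DD(X)$ involves only orbits with at most $b$ points, then there is an admissible family $W$ with $\DD(W)=-\DD(X)$ and $|W|\prec_b\|\DD(X)\|$.
\end{lemma}

\begin{proof}
Discrepancies of admissible families are closed under addition. They are also closed under negation: embed $X$ in a $G$-set $Y$ and take the family $(Y\setminus X_v)$. Those involving only orbits with at most $b$ points therefore form a subgroup of some $\bbZ^n$. Apply Observation \ref{obs:lattice} to it, and build $W$ from copies of fixed families with discrepancies $\pm u_j$.
\end{proof}

\subsection*{Outline of the proof}
Stability of the vertex groups turns an asymptotic action into a family whose two restrictions to each edge group are almost isomorphic. If the edge groups are finite, the discrepancy is then a small vector in a space of fixed dimension. This is the situation of \cite{LL}. For infinite edge groups two difficulties arise. Almost isomorphic $\bbZ$-sets need not have a single cycle length in common, and there are infinitely many kinds of orbits.

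The first difficulty is resolved in \S\ref{sec:surgery}, where the actions at $V_0$ are modified so as to contain exact copies of the neighbouring edge actions. The second is resolved in \S\ref{sec:back}, where the bound $b$ is removed from Lemma \ref{lem:bounded}. Both steps use the extension result of \S\ref{sec:precovers}, and both add points. In \S\ref{sec:shrink} we make room for these points by first moving the asymptotic action to a slightly smaller set.

Admissibility serves only to accommodate subgroups $\BS(1,n)$ with $|n|\ge2$. On a first reading one may take all $\nu_e=1$, so that everything is admissible.

\section{Precovers}\label{sec:precovers}

Fix $v\in V_0$ and write $F=G_v$. Let $E_1,\dots,E_k$ be the infinite edge groups at $v$, with their data $z_i$ and $\nu_i$. The group $F$ acts properly, cocompactly and without inversions on a tree $T$. Each $E_i$ preserves a unique line $\ell_i\subset T$. By almost malnormality $E_i=\Stab(\ell_i)$, and the $\ell_i$ lie in distinct orbits. Let $L$ be the disjoint union of all translates of the $\ell_i$, with its natural map $L\to T$.

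There is a bound $h$ on the number of lines of $L$ through an edge of $T$. Two distinct lines of $L$ cannot share a ray. Otherwise suitable translations $g,g'$ along them would have $g^{-n}g'^n$ in one finite vertex stabilizer for all $n\geq0$, and so would have a common non-trivial power. There are finitely many orbits of pairs of lines which meet. Hence there is $D\ge2$ such that \emph{distinct lines of $L$ share fewer than $D$ edges}. Put $M=3D$.

A \emph{precover} of $T$ or of $L$ is a graph $P$ on which $F$ acts with finitely many orbits, together with an equivariant locally injective graph map to $T$ or to $L$. It is a \emph{cover} if the map is locally bijective. This is an equivariant form of a standard tool in subgroup separability; compare \cite{Wise00}. All embeddings of precovers are equivariant and respect the projections. We write $\#P$ for the number of orbits of vertices and edges, and use the same symbol for other invariant sets.

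Covers of $T$ are the graphs $T\times X$, where $X$ is an $F$-set. Covers of $L$ correspond in the same way to tuples of possibly empty $E_i$-sets. In both cases $\#$ is comparable to cardinality. The pullback $P^L=P\times_TL$ corresponds to restriction from $F$ to the groups $E_i$.

Let $P$ be a precover of $T$. A \emph{free end} is a pair $(p,e)$, where $p$ is a vertex of $P$ and $e$ is an edge of $T$ at the image of $p$ which has no lift at $p$. The set of free ends is denoted $\partial P$. By cocompactness, each component of $P^L$ is a finite segment or a full line. The latter are the \emph{lines of $P$}. Those over $\ell_i$ form an $E_i$-set, and $P$ is \emph{admissible} if these sets are admissible for all $i$.

The goal of this section is to join the segments of a precover in a prescribed way at linear cost.

\begin{proposition}\label{prop:ext}
Let $P$ be an admissible precover of $T$ and $Q$ an admissible cover of $L$. Let $Q_0$ be an invariant union of components of $P^L$, embedded in $Q$ so that distinct components are at distance at least $M$. Then there are an admissible cover $P'\supset P$ and an embedding $Q\to (P')^L$ which is the identity on $Q_0$, with
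\[\#(P'\setminus P)\prec\#\partial P+\#(Q\setminus Q_0).\]
\end{proposition}

We first insert $Q$ and then complete the result to a cover.

\begin{lemma}\label{lem:wire}
Under the assumptions of Proposition \ref{prop:ext} there are an admissible precover $P_2\supset P$ and an embedding $Q\to P_2^L$ which is the identity on $Q_0$, with $\#(P_2\setminus P)+\#\partial P_2\prec\#\partial P+\#(Q\setminus Q_0)$.
\end{lemma}

\begin{proof}
At each free end $(p,e)$ attach a copy of the finite tree formed by all reduced paths of length at most $D$ in $T$ that begin with $e$. This gives a precover $P_1$. The inclusion of $Q_0$ extends to an embedding in $P_1^L$ of the $D$-neighbourhood $Q_1$ of $Q_0$ in $Q$. The endpoints of $Q_1$ go to leaves of the attached trees. Different endpoints go to different leaves, since distinct lines share fewer than $D$ edges.

Regard the remaining part of $Q$ as a graph over $T$, and attach it to $P_1$ at these leaves. Each leaf receives at most one new edge, which points away from its tree. Thus we obtain a precover $P_2$. All its free ends are at new vertices, which gives the estimate. The map $Q\to P_2^L$ sends each component isomorphically onto a line. Distinct components have distinct images, because each of them either lies in $Q_0$ or contains a new edge of its own.

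A line of $P_2$ not contained in $P$ must contain an edge of $P_2\setminus P_1$. It then follows an entire component of $Q\setminus Q_1$, which has at least $D$ edges, and so it is a component of $Q$. Hence $P_2$ is admissible.
\end{proof}

The next two lemmas are consequences of known results on Dehn fillings.

\begin{lemma}\label{lem:fill}
If $m_1,\dots,m_k$ are sufficiently large, then $\overline F=F/\langle\!\langle z_1^{m_1},\dots,z_k^{m_k}\rangle\!\rangle$ is hyperbolic and its quasiconvex subgroups are separable. The groups $E_i/\gen{z_i^{m_i}}$ and the finite subgroups of $F$ embed in $\overline F$.
\end{lemma}

\begin{proof}
The group $F$ is hyperbolic relative to the $E_i$, so everything except separability is the Dehn filling theorem \cite{Osin}. In particular the kernel $N$ acts freely on $T$. Attach a polygon to $N\backslash T$ along each circle of $N\backslash L$. The resulting complex is simply connected, and $\overline F$ acts on it properly and cocompactly. Its pieces have fewer than $D$ edges, so it satisfies $C'(1/6)$ for large $m_i$. Wise's walls in such a complex are canonical and yield a proper cocompact action of $\overline F$ on a CAT(0) cube complex (\cite{Wise04}, see also \cite{MS} for non-free actions). Quasiconvex subgroups of cubulated hyperbolic groups are separable by Agol's theorem \cite{Agol}.
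\end{proof}

\begin{lemma}\label{lem:hall}
Every admissible precover of $T$ embeds in an admissible cover.
\end{lemma}

\begin{proof}
We may assume that $P=F\times_\Lambda T'$, where $\Lambda\le F$ acts cocompactly on a subtree $T'$. Then $\Lambda$ is quasiconvex. Choose $m_i$ large, coprime to $\nu_i$ and divisible by the order of $z_i$ on the lines of $P$ over $\ell_i$. If $\Lambda\cap gE_ig^{-1}$ is infinite, then $g\ell_i\subset T'$ is a line of $P$, and so $gz_i^{m_i}g^{-1}\in\Lambda$. In all sufficiently long fillings with this property, the image of $\Lambda$ is quasiconvex and avoids the image of any given element outside $\Lambda$. This is \cite[Propositions 4.3 and 4.5]{AGM}; for groups with torsion see \cite[Appendix B]{MMP} and \cite{GM}.

The elements $g\notin\Lambda$ with $gT'\cap T'\neq\emptyset$ form finitely many double cosets of $\Lambda$. By Lemma \ref{lem:fill} they are avoided by some finite index subgroup $\Lambda'\supset\Lambda$ pulled back from $\overline F$. Thus $P$ embeds in $T\times F/\Lambda'$. This cover is admissible since each $z_i^{m_i}$ acts trivially on $F/\Lambda'$.
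\end{proof}

We will use the following covers of $L$. Let $\ell=g\ell_i$ and $z=gz_ig^{-1}$, and let $K$ be a subgroup fixing $\ell$ pointwise. The element $z$ centralizes the pointwise stabilizer of $\ell$, because that group and $\gen z$ are normal in $\Stab(\ell)$ and intersect trivially. The \emph{circle} $C(\ell,K,n)=F\times_{\gen{K,z^n}}\ell$ is admissible when $n$ is coprime to $\nu_i$. For a segment $I\subset\ell$, the precover $F\times_KI$ embeds in $C(\ell,K,n)$ for all large $n$.

The next lemma is an analogue of the quantitative separability theorem for surfaces in \cite{LLM}.

\begin{lemma}\label{lem:linear}
Every admissible precover $P$ of $T$ embeds in an admissible cover $P'$ with $\#(P'\setminus P)\prec\#\partial P$.
\end{lemma}

\begin{proof}
\emph{Step 1. Completing to a cover.} The vertex fibres of $P$ form a family over the graph of finite groups $F\backslash T$. Its discrepancy at an edge $e$ is, up to sign, the difference of the $\Stab(e)$-sets of free ends at the two ends of $e$. By Lemma \ref{lem:bounded} it can be cancelled by adding $\prec\#\partial P$ orbits of isolated vertices. Now the free ends can be paired equivariantly by new edges. We obtain a cover $P_1\supset P$, which may not be admissible.

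\emph{Step 2. Isolating the inadmissible lines.} A set of edge orbits in a cover is a set of \emph{sites} if every inadmissible orbit of lines passes through one of them and no line passes through two of them. We modify $P_1$ outside $P$ so that it has a set of sites.

Let $f=F\times_Ke$ be an orbit of closed edges, viewed as a precover. Each orbit $\lambda$ of components of $f^L$ can itself be viewed as a precover $f_\lambda$ of $T$, and $f_\lambda^L$ contains a tautological copy $\lambda'$ of $\lambda$. Consider the precover $f\sqcup\bigsqcup_\lambda f_\lambda$. Place each pair $\lambda,\lambda'$ far apart on one long admissible circle, and place every other orbit of the pullback on a long admissible circle of its own. Lemmas \ref{lem:wire} and \ref{lem:hall} give an admissible cover $U_f$ containing all these circles. Fix one such cover for each of the finitely many isomorphism classes of $f$.

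For each edge orbit $f$ of $P_1\setminus P$, cut $f$ both in $P_1$ and in a new copy of $U_f$, and reglue crosswise. A line which crosses no reglued edge is admissible. Any other line passes through some $\lambda'$. For each inadmissible orbit of lines choose one such $\lambda'$, and declare $f_\lambda$ to be a site. The other lines through $f_\lambda$ form circles of their own and meet no other site. We have obtained a cover $P_2\supset P$ with a set of sites outside $P$, and $\#(P_2\setminus P)\prec\#\partial P$.

\emph{Step 3. Repairing the sites.} Deleting the open edges of a set of sites from a cover leaves an admissible precover $R$. Let $\Omega_i$ be the set of its free ends along $\ell_i$. Following a segment of $R^L$ to its other end defines an $E_i$-equivariant involution $\alpha$ of $\Omega_i$. It preserves the set of free ends belonging to each site. The \emph{class} of a site is the isomorphism class of its set of free ends, as an $F$-space over the oriented edges of $T$, together with the involutions induced by $\alpha$ on its parts of the finite sets $\gen{z_i^{\nu_i}}\backslash\Omega_i$. There are finitely many classes.

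Suppose that $R$ is completed to a cover by attaching a piece $W$ along $\partial R$. Following lines through $W$ defines a second involution $\beta$ of $\Omega_i$. The lines over $\ell_i$ which meet both $R$ and $W$ form the $E_i$-set $\Omega_i/\gen{\alpha,\beta}$. An $E_i$-set $Y$ is admissible exactly when $z_i$ acts trivially on $\gen{z_i^{\nu_i}}\backslash Y$. Consequently, if $W$ completes $R$ admissibly, then it does the same for any other cover having the same number of sites of each class.

Apply Observation \ref{obs:lattice} to the set of vectors that count the sites of each class, over all covers with sites. We get vectors $u_j$, realized by fixed covers $C_j$. By Lemma \ref{lem:hall} each $C_j$, with its sites deleted, is completed admissibly by some fixed piece $W_j$. Write the vector of $P_2$ as $\sum a_ju_j$ with $\sum|a_j|\prec\#\partial P$. Add $|a_j|$ copies of $C_j$ to $P_2$ whenever $a_j<0$. Then delete all sites and attach $a_j$ copies of $W_j$ whenever $a_j>0$. This is the required cover.
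\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Apply Lemma \ref{lem:linear} to the precover given by Lemma \ref{lem:wire}.
\end{proof}

\section{Surgery along the edge groups}\label{sec:surgery}

We keep the notation of \S\ref{sec:precovers} and show that small perturbations of the actions of the groups $E_i$ can be followed exactly by the action of $F$.

\begin{proposition}\label{prop:surgery}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $X$ be an $F$-set, let $Y_i$ be admissible $E_i$-sets and let $s_i:Y_i\to X$ be $\delta$-isomorphisms of $E_i$-sets. Then there are an admissible $F$-set $X'$, an $\eps$-isomorphism $\iota:X\to X'$ and $E_i$-embeddings $Y_i\to X'$ which agree with $\iota\circ s_i$ outside $\eps|X|$ points.
\end{proposition}

Cutting a line at an edge damages the other lines through that edge. A line which is cut at two distant places can be restored to its original length by Proposition \ref{prop:ext}. We therefore need a sparse set of cuts in which every damaged stretch of a long line is cut many times. It is supplied by a combinatorial lemma.

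\begin{lemma}\label{lem:sunflower}
For every $\beta>0$ there is $d$ with the following property. Let $(B_f)$ be an indexed family of subsets of size at most $h$ of a finite set $V$, such that each element lies in $B_f$ for at least $d$ indices $f$. Then every $V'\subset V$ is contained in a set $\calS$ with $|\calS|\le h|V'|+\beta|V|$ such that each $x\in\calS$ satisfies $x\in B_f\subset\calS$ for at least $M$ indices $f$.
\end{lemma}

\begin{proof}
Assume $\beta<1$. Put $p=\beta/2h$ and choose $m$ with $hM^2(1-p^h)^m\le p$. Let $d$ be large. By the sunflower lemma \cite{ER}, for each $x$ there are $Mm$ indices whose sets $B_f$ contain $x$ and have all pairwise intersections equal to one set $K_x$. (If some set is repeated $Mm$ times, use its repetitions.) The \emph{petals} $B_f\setminus K_x$ of $x$ are disjoint.

Put each element of $V$ in a set $W$ independently with probability $p$. The probability that fewer than $M$ petals of a given $x$ lie in $W$ is at most $M(1-p^h)^m$. For every such $x$, add $M$ of its petals to $W$. The expected size of the enlarged set is at most $2p|V|$. Fix an outcome of at most this size and let $\calS=\bigcup_{x\in W\cup V'}K_x$. This set contains $W\cup V'$ and has the required size. For $x\in W\cup V'$, each element of $K_x$ lies in $M$ of the sets $B_f\subset K_x\cup W\subset\calS$.
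\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surgery}]
Let $P=T\times X$ and let $Q$ be the cover of $L$ given by the sets $Y_i$. Choose representatives $u$ for the $E_i$-orbits of vertices of $\ell_i$. Identify the fibres of $Q$ and $P^L$ over $u$ by the restriction of $s_i$ to the largest $\Stab_{E_i}(u)$-invariant set on which it is defined and equivariant. Extend these identifications equivariantly, and identify two edges if their endpoints are identified. This leaves $\prec\delta|X|$ orbits of cells unmatched. Delete from $P$ the images of the unmatched cells of $P^L$, together with all edges at deleted vertices. We obtain a precover $P_*\subset P$ and an embedding $P_*^L\subset Q$, with $\#(P\setminus P_*)+\#(Q\setminus P_*^L)\prec\delta|X|$.

Fix $\beta>0$, take $d$ from Lemma \ref{lem:sunflower} and put $r=hd$. The components of $F\backslash P^L$ are cycles and paths. Divide each one that has at least $r$ edges into \emph{blocks} of between $r$ and $2r$ consecutive edges. We use the same word for the intervals of $P^L$ which lift them. Let $V$ be the set of blocks in the quotient, so that $|V|\prec|X|/r$. For an edge orbit $f$ of $P$, let $B_f$ be the set of blocks containing an edge over $f$. Then $|B_f|\le h$, and each block lies in $B_f$ for at least $d$ values of $f$. Let $V'$ consist of the blocks not contained in $P_*^L$ and the blocks adjacent to them. The lemma gives $\calS\supset V'$ with
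\[|\calS|\prec(\delta+\beta/r)|X|.\]

For each block $x\in\calS$ select $M$ orbits $f$ with $x\in B_f\subset\calS$. Let $P_0$ be $P_*$ with all selected edges removed. Blocks outside $\calS$ remain intact in $P_0^L$, and each block in $\calS$ is missing at least $M$ edges. The lines of $P_0$ are components of $Q$, so $P_0$ is admissible.

Let $Q_0$ be the union of those components of $P_0^L$ which are lines or contain a block outside $\calS$. A segment of $Q_0$ ends in a block of $\calS$ adjacent to a block outside $\calS$. By the choice of $V'$, the former block lies in $P_*^L\subset Q$. The stretch from its first missing edge to its last has length at least $M$, and its interior is disjoint from $Q_0$. Hence distinct components of $Q_0$ are at distance at least $M$ in $Q$.

The complement of $Q_0$ in $P^L$ lies over the blocks of $\calS$ and over the components with fewer than $r$ edges which have lost a cell. Therefore
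\[\#(P\setminus P_0)+\#\partial P_0+\#(Q\setminus Q_0)\prec r(\delta|X|+|\calS|)\prec(r\delta+\beta)|X|.\]
Proposition \ref{prop:ext} gives an admissible cover $P'=T\times X'$ containing $P_0$, with the same bound on $\#(P'\setminus P_0)$. It also gives an embedding $Q\to(P')^L$, that is, $E_i$-embeddings $Y_i\to X'$.

Fix a vertex $o\in T$. Let $\iota(x)$ be the component of $P'$ containing $(o,x)$, whenever this vertex lies in $P_0$. Let $T_0$ be a finite subtree containing $o$, the representatives $u$, and $g^{-1}o$ for all generators $g$. If $T_0\times\{x\}\subset P_0$ then $\iota(gx)=g\iota(x)$ for all generators $g$. If moreover $(u,x)\in Q_0$ for a representative $u\in\ell_i$, then $s_i^{-1}(x)$ is sent to $\iota(x)$. These conditions fail for $\prec(r\delta+\beta)|X|$ points. It remains to choose $\beta$ and then $\delta$ small enough.
\end{proof}

\section{From families back to actions}\label{sec:back}

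We now remove the bound on orbit sizes from Lemma \ref{lem:bounded}.

\begin{proposition}\label{prop:cancel}
For every admissible family $X$ there is an admissible family $W$ with $\DD(W)=-\DD(X)$ and $|W|\prec\|\DD(X)\|$.
\end{proposition}

Two lemmas are needed.

\begin{lemma}\label{lem:efficient}
Every tame graph of groups is efficient.
\end{lemma}

\begin{proof}
Let $X$ be an admissible family. For each infinite edge $e$ choose a large integer $a_e$, coprime to $\nu_e$, such that $z_e^{a_e}$ acts trivially on $X_{t(e)}$. Let $v\in V_1$. By (T2), applied to the sets $G_e/\gen{z_e^{a_e}}$, there is a finite index subgroup $N_v\lhd G_v$ which acts trivially on $X_v$, meets the finite edge groups trivially, and meets each infinite edge group in $\gen{z_e^{m_e}}$ for some multiple $m_e$ of $a_e$.

For $v\in V_0$, the filling of $G_v$ with exponents $m_e$ acts on $X_v$. It is residually finite by Lemma \ref{lem:fill}, so there is a finite index subgroup $N_v\lhd G_v$ with the same three properties and the same exponents. The groups $G_v/N_v$ now form a graph of finite groups whose fundamental group is a quotient of $G$. That graph of groups is efficient, and $X$ is a family over it.
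\end{proof}

\begin{lemma}\label{lem:long}
Let $F$ and $E_1,\dots,E_k$ be as in \S\ref{sec:precovers}. For every $\theta>0$ and all sufficiently large $b$, every admissible transitive $E_i$-set $\tau$ occurs as an orbit in an admissible $F$-set $Y$ with $|Y|\le b|\tau|$, in which the remaining orbits of $E_1,\dots,E_k$ with more than $b$ points have total size at most $\theta|\tau|$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_i$ and $\tau=E_i/\Lambda$. Let $K$ be the kernel of the action of $\Lambda$ on $\ell$. There are finitely many possibilities for $K$. Fix an edge $e\subset\ell$ and let $f=F\times_Ke$. The orbits of components of $f^L$ correspond to the $K$-orbits of lines through $e$. Place the one belonging to $\ell$ on the circle $C(\ell,K,m)$, where $m$ is large and coprime to $\nu_i$. Place each of the others on its own long admissible circle, chosen independently of $m$. Proposition \ref{prop:ext} gives an admissible cover $P_m\supset f$ in which these circles are exactly the lines through $f$.

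Orient the edges of $f$ invariantly. Take $q$ copies of $P_m$ with these open edges removed. For every edge $(p,p')$ of $f$ and every $j<q$, join the $j$-th copy of $p$ to the $(j+1)$-st copy of $p'$. This gives an admissible precover $P$, and $P^L$ consists of
\begin{enumerate}[label=(\roman*)]
\item copies of the lines of $P_m$ that avoid $f$,
\item one orbit $F\times_KI$, where $I\subset\ell$ is the segment between $e$ and $z_i^{mq}e$,
\item further segments, with $\prec q$ orbits of cells in total.
\end{enumerate}
The constant in (iii) does not depend on $m$.

Let $J$ be a fundamental interval for $\Lambda$ on $\ell$. Its length is comparable to $|\tau|$. Suppose that $\tau$ is large, and take the largest $q$ for which a $\gen{z_i}$-translate of $I$ lies in $J$ at distance at least $M$ from both ends. Then $q\prec|\tau|/m$. As $z_i$ centralizes $K$, the precover $Q_0=F\times_KI$ embeds in $Q=F\times_\Lambda\ell$, and $\#(Q\setminus Q_0)\prec m$. Also $\#\partial P=2$. Proposition \ref{prop:ext} completes $P$ to an admissible cover $T\times Y$ containing $Q$, by adding $\prec m$ orbits.

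We have $|Y|\prec_m|\tau|$, and each orbit coming from (i) has $\prec_m1$ points. The orbits other than these and $\tau$ have total size $\prec|\tau|/m+m$. For a suitable fixed $m$ this is at most $\theta|\tau|$ for all but finitely many $\tau$. Realize each exceptional $\tau$ by Proposition \ref{prop:ext} with $P=\emptyset$, and take $b$ larger than the resulting sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Call an orbit \emph{large} if it has more than $b$ points, where $b$ exceeds the orders of the finite edge groups and is specified below. Let $a$ be the norm of the large part of $\DD(X)$. Adding a set at a vertex of $V_1$ can only decrease the coefficients of large orbits, and adding one at a vertex of $V_0$ can only increase them.

For each large orbit with positive coefficient, counted with multiplicity, add a set provided by (T2). The large part now has no positive coefficients and has norm at most $ca$, where $c$ depends only on $\calG$. Choose $b$ so that Lemma \ref{lem:long} holds with $\theta=1/(2c)$ at all vertices of $V_0$. For each large orbit with negative coefficient, counted with multiplicity, add a set provided by that lemma. We have added $\prec a$ points, and the large part now has norm at most $a/2$.

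Since this norm is an integer, repeating the procedure eliminates the large part after adding $\prec a$ points altogether. The remaining discrepancy has norm $\prec\|\DD(X)\|$. It is cancelled by Lemmas \ref{lem:efficient} and \ref{lem:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}(1)]
Consider an asymptotic action of $G$ on sets $X_n$ and put $N=|X_n|$. All vertex groups are flexibly P-stable, those at $V_0$ by \cite{LL}. We get a family $(X_v)$ approximating the restrictions to the vertex groups. The stable letters give $o(1)$-isomorphisms $s_e:X_{o(e)}\to X_{t(e)}$ of $G_e$-sets.

Fix $\eps>0$ and let $n$ be large. Apply Proposition \ref{prop:surgery} at each vertex of $V_0$, taking as $Y_i$ the sets $X_{o(e)}$ for the infinite edges $e$ at that vertex. After this change of $\prec\eps N$ points the family is admissible, and $s_e$ is an equivariant embedding for each infinite edge. For a finite edge, restrict $s_e$ to the largest invariant set on which it is defined and equivariant. Now each $s_e$ is an isomorphism between invariant subsets whose complements have $\prec\eps N$ points. In particular $\|\DD(X)\|\prec\eps N$.

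Add the family $W$ given by Proposition \ref{prop:cancel}. The complements of the domain and of the range of each $s_e$ become isomorphic, so $s_e$ extends to an isomorphism. We obtain a $G$-set. Each generator of $G$ acts on it by a fixed word in the vertex groups and the maps $s_e^{\pm1}$, and so agrees with the asymptotic action outside $\prec\eps N$ points. Adding $\prec\eps N$ fixed points if necessary, we may regard this $G$-set as containing $X_n$. Finally let $\eps$ tend to zero.
\end{proof}

\section{Shrinking actions}\label{sec:shrink}

We work in the ultraproduct $\XX$. Two partially defined maps are \emph{$\eps$-close} if they agree on a set of measure at least $1-\eps$. Two actions are $\eps$-close if their generators are.

\begin{definition}
An action of a group $H$ on $\XX$ is \emph{shrinkable} relative to subgroups $H_1,\dots,H_k$ if for every $\eps>0$ and all sufficiently small $\eta>0$ there is an $\eps$-close action of $H$ on a set $A$ of measure $1-\eta$ such that, for each $i$,
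\begin{enumerate}[label=(\alph*)]
\item there is an internal $H_i$-equivariant injection $j_i:A\to\XX$ which is $\eps$-close to the identity, and
\item the type of $H_i$ on $A$ is $1-\eta$ times its type on $\XX$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:shrink}
An action of a vertex group $G_v$ on $\XX$ is shrinkable relative to the incident edge groups in each of the following cases:
\begin{enumerate}
\item $G_v$ is amenable,
\item $v\in V_0$ is hanging,
\item $v\in V_0$ and the action is free.
\end{enumerate}
\end{proposition}

The idea is to delete points uniformly and to reconnect the rest without changing what is seen locally. Matching edges of a tree according to their local data goes back to the proof by Elek and Lippner \cite{EL} that treeable equivalence relations are sofic. In the hanging case the trees come from the dual forests of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}.

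A \emph{model} for an action of $H$ on $\XX$ is an equivariant measure preserving map $\pi:\XX\to Z$ to a standard probability $H$-space with $\Stab(\pi x)=\Stab(x)$. Models exist. For each $g\in H$, partition $\XX$ into the fixed set of $g$ and three sets which $g$ moves off themselves, and code points by all translates of these partitions. An invariant set of measure $c$ which is independent of $\pi$ has $c$ times the type of $\XX$.

\begin{lemma}\label{lem:model}
Let $\pi:\XX\to Z$ be a model and $K\le H$.
\begin{enumerate}[label=(\alph*)]
\item If the orbit relation of $K$ on $Z$ is hyperfinite, then there are $K$-invariant sets independent of $\pi$ of any given measure $c\in[0,1]$.
\item If $K$ is finite and $A,A'$ are two such sets of equal measure, then there is a $K$-equivariant internal bijection $A\to A'$ which preserves $\pi$ and is the identity on $A\cap A'$.
\end{enumerate}
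\end{lemma}

\begin{proof}
(a) Exhaust the orbit relation by an increasing sequence of finite Borel subrelations $R_m$, with Borel transversals $Z_m$. Choose a subset of $\pi^{-1}(Z_m)$ of conditional measure $c$ over $Z_m$. To do so, take the proportion $c$ over each cell of finer and finer finite partitions, and diagonalize. As $\pi$ is bijective on orbits, $R_m$ lifts to $\XX$. The saturation of the chosen subset has measure $c$ and is independent of $\pi$. These saturations are asymptotically $K$-invariant, and another diagonalization gives an invariant set.

(b) The sets $A\setminus A'$ and $A'\setminus A$ project to the same measure on $Z$. Match their parts over a Borel transversal for $K$, again cell by cell and diagonalizing. The matching extends equivariantly because $\pi$ preserves stabilizers.
\end{proof}

Part (a) applies to all amenable $K$ by \cite{OW}.

Suppose that $H$ also acts on a simply connected simplicial complex, and that simplex stabilizers are finite and fix their simplices pointwise. Let $A_u\subset\XX$ be sets indexed by the vertices, with $A_{gu}=gA_u$. A \emph{connection} assigns to each oriented edge $e=(u,u')$ an internal bijection $\theta_e:A_u\to A_{u'}$ preserving $\pi$, such that $\theta_{\bar e}=\theta_e^{-1}$ and $\theta_{ge}=g\theta_eg^{-1}$. If all $A_u$ have measure $1-\eta$ and are independent of $\pi$, then Lemma \ref{lem:model}(b) provides a connection with $\theta_e$ equal to the identity on $A_u\cap A_{u'}$. We call such a connection \emph{minimal}.

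A connection is \emph{flat} if the composition around each triangle is the identity. In this case composition along paths gives well-defined maps $\theta_{u,u'}:A_u\to A_{u'}$ for all pairs of vertices, and
\begin{equation}\label{eq:star}
g*x=\theta_{go,o}(gx)
\end{equation}
defines an action of $H$ on $A_o$ for each base vertex $o$. The map $\theta_{o,o'}$ intertwines the actions based at $o$ and at $o'$, and $\pi$ is equivariant for all of them.

\begin{proof}[Proof of Proposition \ref{prop:shrink}]
Case (1) follows from Lemma \ref{lem:model}(a), with $j_i$ the inclusion. In the other cases write $F=G_v$ and let $E_i$ be the infinite edge groups.

\emph{Case (2).} Triangulate the surface $\Sigma$ invariantly, so that simplex stabilizers fix their simplices pointwise. The stabilizer of every triangle is then the finite kernel $K$ of the action. The groups $E_i$ are the stabilizers of boundary lines $\sigma_i$, which lie in distinct orbits.

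Take a model $\pi:\XX\to Z$. Consider the graph whose vertices are the $F$-orbits of pairs $(\Delta,z)$, where $\Delta$ is a triangle and $z\in Z$. The orbits of $(\Delta,z)$ and $(\Delta',z)$ are adjacent when $\Delta$ and $\Delta'$ share a side. This is a measure preserving Borel graph of bounded degree on finitely many copies of $K\backslash Z$, and its components correspond to the $F$-orbits in $Z$. Where the components are finite or two-ended, the orbit relation is hyperfinite \cite{JKL,Miller}. Over that part of $Z$ we argue as in Case (1). Since the two invariant parts of $\XX$ can be shrunk separately, we may assume that no component is finite or two-ended.

A locally finite measure preserving Borel graph without such components has, almost everywhere, a Borel spanning forest all of whose trees are one-ended \cite{CGMT}. Direct these trees towards their ends. For almost every $z$, this assigns to each triangle an interior edge among its sides, its \emph{exit}, equivariantly in $(\Delta,z)$. No edge is the exit of two triangles, and each triangle is reached from only finitely many others by following exits.

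Use Lemma \ref{lem:model}(a) to choose an equivariant system of sets $A_u$ of measure $1-\eta$, independent of $\pi$, with a single $E_i$-invariant set serving for all vertices $u\in\sigma_i$. Let $\theta$ be a minimal connection. It is the identity along each $\sigma_i$, but it need not be flat.

Given an edge $e$ and a point $z$, define a path $\gamma(e,z)$ as follows. Start with $e$, and repeatedly replace any edge which is the exit of a triangle by the other two sides of that triangle. The process terminates by the finiteness property above. Let $\theta'_e(x)$ be the transport of $x$ by $\theta$ along $\gamma(e,\pi x)$. There are countably many paths and $\theta$ preserves $\pi$, so $\theta'$ is again a connection. It is flat, because for almost every $z$ its value on the exit of any triangle is the composition of its values on the other two sides. It is still the identity along each $\sigma_i$.

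We have $\theta_e'(x)=x$ whenever $x\in A_u$ for all vertices $u$ of $\gamma(e,\pi x)$. By independence, this condition fails on a set of measure at most
\[\int_Z\min\big\{1,\ \eta\cdot(1+\operatorname{length}\gamma(e,z))\big\}\,dz .\]
The paths do not depend on $\eta$, so the integral tends to $0$ with $\eta$. Hence, for small $\eta$, the action \eqref{eq:star} defined by $\theta'$ is $\eps$-close to the given one.

For the edge group $E_i$ choose a vertex $u\in\sigma_i$, and for a finite edge group choose a vertex $u$ which it fixes. In both cases the new action based at $u$ restricts on the edge group to the original action on $A_u$. So $\theta'_{o,u}$ is the required injection, and the type is correct because $A_u$ is independent of $\pi$.

\emph{Case (3).} We may assume that $F$ is infinite. We use the tree $T$ and the lines of \S\ref{sec:precovers}. For each $i$, partition $\XX$ into $m$ sets of measure $1/m$ which are $E_i$-invariant. Translating gives a partition for every line of $L$. For each of finitely many orbit representatives $u$ of the vertices of $T$, choose one part for each line through $u$ so that these parts intersect in positive measure. Translate the chosen parts back to the lines $\ell_i$, let $S_i$ be the union of those belonging to $\ell_i$, and put $S_{g\ell_i}=gS_i$. Then $\mu(S_i)\prec1/m$, and the $\Stab(u)$-invariant set $\bigcap_{\ell\ni u}S_\ell$ has positive measure for every vertex $u$. For small $\eta$, choose subsets $B_u$ of measure $\eta$ in these intersections, equivariantly in $u$.

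Label the points of $X_n$ by independent fair bits. As the action is free, Chebyshev's inequality and a diagonal argument show that some labelling defines a map $\pi$ to the Bernoulli shift $\{0,1\}^F$ of which every $B_u$ is independent. This is a model. Take a minimal connection on the sets $A_u=\XX\setminus B_u$. It is flat since $T$ is a tree. The action \eqref{eq:star} is $O(\eta)$-close to the given one, and it is free because $\pi$ is equivariant. In particular all types are correct.

Finite edge groups are treated as in Case (2). For $u\in\ell_i$, the new action of $E_i$ based at $u$ coincides with the original one on $\XX\setminus S_i$. Its restriction to $S_i\setminus B_u$ embeds in the original action on $S_i$, by Lemma \ref{lem:model}(a) and Theorem \ref{thm:NS}. Together with $\theta_{o,u}$ this gives an equivariant injection which is $O(\eta+1/m)$-close to the identity. Choose $m$ large and then $\eta$ small.
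\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}(2) and (3)]
Suppose that the conclusion fails. After passing to a subsequence, there is an asymptotic action, which is a sofic approximation in case (2), whose terms stay a fixed positive distance from all actions of $G$ on $X_n$. It defines an action on $\XX$. Apply Proposition \ref{prop:shrink} at all vertices with the same $\eps$ and the same $\eta\le\eps$. We obtain actions of the groups $G_v$ on sets $A_v$.

For an edge $e$, the injections $j$ and the stable letter identify $A_{o(e)}$ and $A_{t(e)}$ with two invariant subsets for one action of $G_e$ on $\XX$. These subsets have the same type, and hence so do their two differences. By Theorem \ref{thm:NS} they are conjugate by a map which is the identity on their intersection. This gives an equivariant internal bijection $A_{o(e)}\to A_{t(e)}$ which is $O(\eps)$-close to the stable letter. Altogether we have an action of $G$ on a set of measure $1-\eta$ which is $O(\eps)$-close to the original one.

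By part (1) of the theorem, this action is represented by $G$-sets with $(1-\eta+o(1))|X_n|$ points along the ultrafilter. They fit inside $X_n$, and we let $G$ fix the remaining points. The resulting actions on $X_n$ are $O(\eps)$-close to the asymptotic action. For small $\eps$ this is a contradiction.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:main}

Let $G$ be as in Theorem \ref{thm:B}. Hanging vertex groups are virtually free, so this includes the setting of Theorem \ref{thm:A}. We begin by rearranging the splitting.

Let $V_0$ be the set of vertices whose groups are not virtually cyclic. For $v\in V_0$, every two-ended subgroup of $G_v$ lies in a unique maximal one. Choose representatives $E$ for the conjugacy classes of those maximal two-ended subgroups which contain an infinite incident edge group. They form an almost malnormal family. For each $E$ add a vertex with group $E$, join it to $v$ by an edge with group $E$, and slide the corresponding old edges to the new vertex. Then collapse every component of the subgraph formed by the vertices outside $V_0$ and the infinite edges between them. Let $V_1$ be the set of collapsed vertices.

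The new splitting satisfies (T1), all its infinite edges join $V_1$ to $V_0$, and hanging vertices remain hanging. Each group $A$ at a vertex of $V_1$ is either finite or a finite graph of two-ended groups with two-ended edge groups. It commensurates its infinite incident edge groups.

\begin{lemma}\label{lem:F2}
The group $G$ contains $F_2\times\bbZ$ if and only if one of the groups $A$ contains $F_2$.
\end{lemma}

\begin{proof}
Suppose that $A$ contains $F_2$, and let $\gen x\cong\bbZ$ be commensurated by $A$. Sending $g$ to $q/p$ when $gx^pg^{-1}=x^q$ defines a homomorphism $A\to\mathbb Q^\times$. Its kernel contains a copy of $F_2$. This copy centralizes a power of $x$, and together they generate $F_2\times\bbZ$.

Conversely, by (T1) every path with three edges in the Bass--Serre tree has finite pointwise stabilizer. Consider a generator of the centre of $F_2\times\bbZ\le G$. It is not hyperbolic, as its centralizer would then be virtually cyclic. So its fixed tree is non-empty and bounded, and $F_2\times\bbZ$ fixes a vertex. That vertex cannot have a virtually free stabilizer.
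\end{proof}

Recall that a \emph{GBS group} is a finite graph of infinite cyclic groups. A GBS group without $F_2$ is $\bbZ$ or some $\BS(1,n)$. Any other residually finite GBS group is virtually $F_m\times\bbZ$ with $m\geq2$ \cite[Corollary 7.7]{Levitt}. If an infinite group $A$ as above is residually finite, then it has a torsion-free normal subgroup $A_0$ of finite index, since it has finitely many conjugacy classes of finite subgroups. This subgroup is a GBS group.

\begin{lemma}\label{lem:cylinder}
If $A$ does not contain $F_2$, then it is amenable, it is P-stable, and it satisfies (T2).
\end{lemma}

\begin{proof}
We may assume that $A$ is infinite. It fixes a vertex, preserves a line or fixes an end of its own Bass--Serre tree. So it is virtually polycyclic or an ascending HNN extension of a two-ended group. In both cases it is residually finite \cite{HW}, and $A_0$ is $\bbZ$ or $\BS(1,n)$. In particular $A$ is amenable.

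By \cite[\S8]{BLT}, a finitely generated amenable group is P-stable if it has countably many subgroups and those with finitely many conjugates are separable. These two conditions hold for $\bbZ$ and $\BS(1,n)$, as shown there. They pass to finite index overgroups, so $A$ is P-stable.

It remains to check (T2) for an infinite incident edge group $E$. Let $\gen z=E\cap A_0$. If $A$ is virtually abelian, let $B\lhd A$ be free abelian of finite index. By Maschke's theorem, $E\cap B$ has an $E$-invariant complement $B'$ in a finite index subgroup of $B$. Then $E$ is a retract of the finite index subgroup $B'\rtimes E$, and we take $\nu=1$.

Otherwise $A_0=U\rtimes\gen t$, where $U\cong\bbZ[1/n]$ and $t$ acts by multiplication by $n$, with $|n|\geq2$. The subgroup $U$ is normal in $A$. The image of $t$ is central in $A/U$, because $\operatorname{Aut}(U)$ is abelian and $A_0/U$ embeds in it. As $\gen z$ is commensurated, $z$ lies in $U$ and is conjugate to $z^n$. Hence all $A$-sets are admissible for $\nu=|n|$.

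Let $\tau=E/\Lambda$ be admissible. Then $\Lambda\cap\gen z=\gen{z^a}$ with $a\le|\tau|$ coprime to $n$. The $\bbZ[1/n]$-submodule $U_a\le U$ generated by $z^a$ is normal in $A$ and meets $E$ in $\gen{z^a}$. Denote images in $A/U_a$ by bars. The group $\overline U$ is cyclic of order $\prec a$. The group $\overline\Lambda$ has order at most $[E:\gen z]$ and meets $\overline U$ trivially.

The element $t$ permutes the $\overline U$-conjugacy classes of complements to $\overline U$ in $\overline U\,\overline\Lambda$. They are counted by $H^1(\overline\Lambda,\overline U)$, whose exponent and number of generators are at most $|\overline\Lambda|$. So some $t'\in Ut^j$ with $1\le j\prec1$ normalizes $\overline\Lambda$. The subgroup $A'=\Lambda U_a\gen{t'}$ has index $\prec a$ in $A$. Since $E$ has finite image in $A/U$, we have $A'\cap E=\Lambda U_a\cap E=\Lambda$. Thus $\tau$ embeds in $A/A'$, as required.
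\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Suppose that $G$ does not contain $F_2\times\bbZ$. By Lemmas \ref{lem:F2} and \ref{lem:cylinder} the new splitting is tame, and the groups at $V_1$ are amenable and P-stable. Theorem \ref{thm:comb} gives all the positive assertions.

Now suppose that $G$ contains $F_2\times\bbZ$ and is flexibly P-stable. A graph of sofic groups with amenable edge groups is sofic \cite{CD,ES}, and a flexibly P-stable sofic group is residually finite \cite{BL}. By Lemma \ref{lem:F2} and the facts recalled after it, some group $A$ is virtually $F_m\times\bbZ$ with $m\ge2$. Ioana \cite[Theorem D]{Ioana} proved that such a group has a sofic approximation which cannot be corrected even flexibly. Pass to a subsequence, on sets $X_n$, none of whose subsequences can be corrected flexibly.

The other vertex groups are residually finite, so they too act freely on the ultraproduct $\XX$. By Theorem \ref{thm:NS}, the two resulting actions of each edge group are conjugate. Hence the action of $A$ on $\XX$ extends to $G$. Flexible P-stability of $G$ now corrects a subsequence of the sofic approximation, which is a contradiction. In particular $G$ is not P-stable either.
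\end{proof}

Corollary \ref{cor:examples} follows. Hyperbolic groups do not contain $F_2\times\bbZ$, and in the other examples the groups $A$ are $\bbZ$ and $\BS(1,n)$.

\section{A hyperbolic group which is not P-stable}\label{sec:counter}

Becker and Lubotzky \cite{BL} showed that deleting one point from large transitive actions of a Kazhdan group gives almost actions which cannot be corrected on the same sets. We transfer this obstruction to a graph of free groups. Fix a finite presentation $\Gamma=\gen{S\mid r_1,\dots,r_p}$ of $\mathrm{SL}_3(\bbZ)$ with $p\geq2$ and non-trivial relators. In this section $F$ is the free group on $S$, and implied constants depend only on the presentation.

We need a quantitative form of their argument. Smoothing the graph of an almost equivariant map by means of property (T) is an idea of Kun and Thom \cite{KT}.

\begin{lemma}\label{lem:rigid}
There is $\eps_0>0$ with the following property. Let $X$ be a transitive $\Gamma$-set. Let $F$ act on a subset $Y\subset X$ so that each generator agrees with its action on $X$ at no fewer than $(1-\eps_0)|X|$ points. If $b$ points of $Y$ are moved by some relator, then $|X|-|Y|\prec b$.
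\end{lemma}

\begin{proof}
Let $\Delta=\sum_{s\in S}(2-s-s^{-1})$. By Ozawa's characterization of property (T) \cite{Ozawa}, there is $\kappa>0$ such that $\Delta^2-\kappa\Delta$ is a finite sum of elements $\xi^*\xi$ in $\mathbb R\Gamma$. In $\mathbb RF$ the same identity holds up to a fixed linear combination of differences $g-g'$, where $g$ and $g'$ have the same image in $\Gamma$. Such elements agree on $X$ and disagree at $\prec b$ points of $Y$. Let $F$ act diagonally on $X\times Y$. For every $f:X\times Y\to[0,1]$ whose row and column sums are at most $1$, we get
\[\|\Delta f\|^2\geq\kappa\langle\Delta f,f\rangle-cb ,\]
where $c>0$ depends only on the presentation.

Let $f_0$ be the indicator function of $\{(y,y):y\in Y\}$ and let $f_t=\exp(-t\Delta)f_0$. This is a convex combination of translates of $f_0$, so the inequality applies to it. The energy $\mathcal E(t)=\langle\Delta f_t,f_t\rangle=\sum_s\|sf_t-f_t\|^2$ satisfies
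\[\mathcal E(0)\le2|S|\eps_0|X|,\qquad \mathcal E'\le-2\kappa \mathcal E+2cb,\qquad \tfrac{d}{dt}\|f_t\|^2=-2\mathcal E .\]
Fix a real number $b'>b$. As long as $\mathcal E\geq2cb'/\kappa$ we have $\mathcal E'\le-\kappa \mathcal E$. So there is a first time $t$ with $\mathcal E(t)\le2cb'/\kappa$. At that time $\|f_t\|^2\geq|Y|-2\mathcal E(0)/\kappa\geq\frac34|X|$, provided that $\eps_0$ is small.

Put $\phi(x)=\max_yf_t(x,y)$. Then $\sum_x\phi(x)\ge\|f_t\|^2$, so the mean $\bar\phi$ is at least $\frac34$. Also $\|s\phi-\phi\|\le\|sf_t-f_t\|$ for each $s\in S$. On $\ell^2(X)$ we have $\Delta^2\geq\kappa\Delta$, and the kernel of $\Delta$ consists of the constants. Hence $\kappa\|\phi-\bar\phi\|^2\le \mathcal E(t)$, and $\phi\le\frac12$ at no more than $32cb'/\kappa^2$ points. Every other $x$ has some $y$ with $f_t(x,y)>\frac12$, and no $y$ serves two points $x$. Therefore $|X|-|Y|\le32cb'/\kappa^2$. Let $b'$ tend to $b$.
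\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Fix a large integer $k$. List as $c_1,\dots,c_q$ all conjugates $gr_jg^{-1}\in F$ with $g$ of length at most $k$. Let $\mathcal U$ be the set of non-trivial elements of the form $c_q^{\omega_q}\cdots c_1^{\omega_1}$ with $\omega_i\in\{0,1\}$. Define
\[G=\Big\langle S,\ t_{u,j}\ (u\in\mathcal U,\ 1\le j\le p)\ \Big|\ u=\prod_{j=1}^pt_{u,j}\,r_j\,t_{u,j}^{-1}\ \ (u\in\mathcal U)\Big\rangle .\]
This group is obtained from the rose on $S$ by attaching, for each $u$, a sphere with $p+1$ holes along $u,r_1,\dots,r_p$. The boundary subgroups of each surface form a malnormal family. So the splitting is acylindrical, and $G$ is hyperbolic by the combination theorem \cite{BF}. By Theorem \ref{thm:B} it is flexibly P-stable and weakly P-stable.

Suppose that $G$ is P-stable. Killing the letters $t_{u,j}$ maps $G$ onto $\Gamma$, so $G$ acts transitively on $X=\mathrm{SL}_3(\bbZ/m\bbZ)$. Delete one point and let $m\to\infty$. By stability, $G$ acts on the remaining set $X'$, with generators which differ from those on $X$ at $o(|X|)$ points. Let $B\subset X'$ be the set of points moved by some $r_j$, so that $|B|=o(|X|)$. Let $B_i$ be the $i$-neighbourhood of $B$ in the Schreier graph of $F$ on $X'$.

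The relations of $G$ imply that each $u\in\mathcal U$ moves at most $p|B|$ points. On the other hand, a random subproduct $c_q^{\omega_q}\cdots c_1^{\omega_1}$ moves each $y\in B_k$ with probability at least $\frac12$ (compare \cite{BLS}). To see this, take the least $i$ with $c_iy\neq y$ and fix all exponents except $\omega_i$. Its two values give two different images of $y$. It follows that $|B_k|\le2p|B|$, and so $|B_{i+1}\setminus B_i|\le2p|B|/k$ for some $0\le i<k$.

Let the generators of $F$ act on $Y=X'\setminus B_i$ by their first return maps. A relator can move $y\in Y$ only if its path from $y$ in $X'$ enters $B_i$, and hence visits $B_{i+1}\setminus B_i$. There are $\prec|B|/k$ such points. For large $m$, Lemma \ref{lem:rigid} gives
\[|B|+1\le|X|-|Y|\le C|B|/k\]
with $C$ independent of $k$. This is impossible for $k\geq C$.
\end{proof}

Theorems \ref{thm:A} and \ref{thm:C} leave open exactly which of the groups in Theorem \ref{thm:B} are P-stable. A first case to decide is the following.

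\begin{question}
Let $w$ be a non-trivial element of a finitely generated free group $F$ which is not a proper power. Is the double $F*_{\gen w}F$ always P-stable?
\end{question}

\end{document}
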